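\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scalar curvature and minimal genus]{Scalar curvature and minimal genus from self-dual harmonic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic adjunction formula for self-dual harmonic $2$-forms on a closed oriented $4$-manifold, with no hypothesis on their zero sets. We deduce an exact formula, in terms of scalar curvature, for the asymptotic minimal genus of the multiples of any class of positive square. This is a four-dimensional analogue of the Kronheimer--Mrowka description of the Thurston norm. We also show that the Seiberg--Witten basic classes of an almost complex $4$-manifold are carried by the zero divisor of any non-trivial closed $J$-anti-invariant form. Hence the existence of such forms depends on the smooth structure.
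\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

It has been known since the work of Kronheimer and Mrowka \cite{KM97} that the Thurston norm of an irreducible $3$-manifold can be recovered from scalar curvature. Stern \cite{St} found a direct explanation: scalar curvature controls the Euler characteristic of the leaves of a harmonic $1$-form (see also \cite{BS}). In dimension four, a Seiberg--Witten basic class bounds the genus of embedded surfaces from below \cite{KM94,MST,FS95}, and it also constrains the scalar curvature \cite{Le}. These are two consequences of one hypothesis, and neither produces a surface from a metric.

The four-dimensional substitute for a harmonic $1$-form is a self-dual harmonic $2$-form. Such a form is symplectic away from its zero set, and Taubes' program \cite{T} seeks to use it to carry symplectic methods over to all $4$-manifolds with $b^+>0$. Generically the zero set is a union of circles, but it can be larger. A closed $J$-anti-invariant form on an almost complex $4$-manifold is self-dual for every compatible metric, and Bonthrone and Zhang \cite{BZ} proved that it vanishes along a $J$-holomorphic subvariety in the canonical class. This suggests asking what remains of the canonical class, and of the adjunction formula, for an arbitrary self-dual harmonic form. The answer leads to a four-dimensional version of the Kronheimer--Mrowka theorem.

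Throughout, $M$ is a closed, connected, oriented smooth $4$-manifold. Surfaces are closed, oriented and smoothly embedded, and homology classes are identified with their Poincar\'e duals. Let $G(A)$ be the least genus of a connected surface in the class $A\in H_2(M;\Z)$. A \emph{harmonic pair} $(g,\alpha)$ consists of a Riemannian metric and a non-trivial closed $g$-self-dual $2$-form. We write $s$ for the scalar curvature, and integrate functions against the Riemannian measure. \emph{The norm on $2$-forms is normalised so that a K\"ahler form has length one.}

\begin{theorem}\label{main}
Let $A\in H_2(M;\Z)$ satisfy $A^2>0$. Then
$$\lim_{k\to\infty}\frac{k^2A^2+2-2G(kA)}{k}=\sup_{(g,\alpha)}\ \frac1{4\pi}\int_M s\,|\alpha|\ \in(-\infty,+\infty],$$
where the supremum is over all harmonic pairs with $[\alpha]=A$ in $H^2(M;\R)$. If a pair attains the supremum, then $\alpha$ is parallel and $g$ is K\"ahler.
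\end{theorem}

For the generator of $H_2(\C P^2)$, for example, both sides equal $3$. The theorem assumes nothing about the fundamental group or the gauge-theoretic invariants of $M$, and its proof uses no gauge theory.

The main step is a statement about a single harmonic pair. Let $Z=\alpha^{-1}(0)$, and define the \emph{canonical degree} of the pair by
$$\kappa(\alpha)=-\frac1{4\pi}\int_{M\setminus Z}\Big(s\,|\alpha|+\frac{|\nabla\alpha|^2}{|\alpha|}\Big).$$
We will see that the integral converges. When $\alpha$ is symplectic with canonical class $K$, Blair's formula \cite{Bl} amounts to $\kappa(\alpha)=K\cdot[\alpha]$.

\begin{theorem}\label{adj}
Let $(g,\alpha)$ be a harmonic pair, and let $A_k\in H_2(M;\Z)$ be classes such that $A_k-k[\alpha]$ is bounded in $H^2(M;\R)$. Then there are connected surfaces $\Sigma_k$ in the classes $A_k$ with
$$2\,\mathrm{genus}(\Sigma_k)-2=A_k^2+k\,\kappa(\alpha)+o(k)\qquad(k\to\infty).$$
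\end{theorem}

For multiples of an integral symplectic class this follows from Donaldson's theorem \cite{D}. The closest earlier result for degenerate forms is due to Auroux, Donaldson and Katzarkov \cite{ADK}. They construct singular Lefschetz pencils when the form vanishes transversely along circles, using an explicit model near the circles. Their theorem does not relate the genus of the fibres to curvature, and it does not apply to the zero sets of \cite{BZ}.

The plan of the proof is as follows. In Section \ref{secdeg} we express $\kappa(\alpha)$ through the curvature of the canonical bundle of $M\setminus Z$; this is the counterpart of Stern's identity. In Section \ref{secrandom} we build a Gaussian section of the line bundle with Chern class $A_k$ out of Donaldson's peak sections. (Random sections were brought into the symplectic setting by Shiffman and Zelditch \cite{SZ}.) Our peak sections have a width which varies from point to point, and this removes the need for a model near $Z$. The zero set of the section need not be symplectic or connected. In Section \ref{sectop} we show that both defects cost only $o(k)$ in genus on average. In Section \ref{secmetric} we go in the opposite direction, construct harmonic pairs from a surface, and finish the proof of Theorem \ref{main}.

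The same arguments show that the two consequences of Seiberg--Witten theory recalled above are equivalent to each other.

\begin{cor}\label{equiv}
For $c\in H^2(M;\R)$ the following are equivalent.
\begin{enumerate}
\item[(a)] $2\,\mathrm{genus}(\Sigma)-2\ge\Sigma^2+|c\cdot\Sigma|$ for all connected surfaces with $\Sigma^2>0$.
\item[(b)] $\kappa(\alpha)\ge|c\cdot[\alpha]|$ for all harmonic pairs.
\item[(c)] $\int_Ms\,|\alpha|\le-4\pi|c\cdot[\alpha]|$ for all harmonic pairs.
\end{enumerate}
\end{cor}

We call such a $c$ an \emph{adjunction class}. When $b^+>1$, every Seiberg--Witten basic class satisfies (a) \cite{KM94,MST,FS95}. For these classes (c) is LeBrun's inequality \cite{Le}; see \cite{FM} for refinements by gauge theory.

In Section \ref{secJ} we return to almost complex manifolds. Almost complex structures are assumed to induce the given orientation. The groups $H_J^\pm(M)$ consist of the classes of closed forms with $\alpha(J\cdot,J\cdot)=\pm\alpha$, and $h_J^\pm$ are their dimensions.

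\begin{theorem}\label{anti}
Let $\alpha$ be a non-trivial closed $J$-anti-invariant form on $(M,J)$. Then $\kappa(\alpha)=0$ for every compatible metric. Every adjunction class lies in $H_J^+(M)$ and is a real linear combination of the classes of the irreducible components of the zero divisor of $\alpha$.
\end{theorem}

This is familiar for the basic classes of a K\"ahler surface \cite{W}, but here $J$ need be neither integrable nor tamed. As an application, we find a manifold homeomorphic to the K3 surface on which $h_J^-=0$ for every $J$. The last section discusses positive scalar curvature and Taubes' program.

\section{The canonical degree}\label{secdeg}

In this section we fix a harmonic pair. Its zero set $Z$ has measure zero \cite{Bar}. Put $f=|\alpha|$, and put $u=\alpha/f$ on $M\setminus Z$. For the whole paper, fix a smooth function $\beta:\R\to[0,1]$ which is $1$ on $(-\infty,\frac12]$ and $0$ on $[\frac34,\infty)$.

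Let $\tau$ be a unit section of $\Lambda^+$ over an open set or a surface $N\subset M$. It defines a complex structure $J_\tau$ on $TM|_N$ by $\tau=g(J_\tau\cdot,\cdot)$. In a suitable local oriented orthonormal coframe, a frame for $\Lambda^+$ is
$$\tau=e^{12}+e^{34},\qquad\tau_2=e^{13}+e^{42},\qquad\tau_3=e^{14}+e^{23}.$$
Write $\nabla\tau=a\otimes\tau_2+b\otimes\tau_3$ and $\gamma=\langle\nabla\tau_2,\tau_3\rangle$. The form $\tau_2+i\tau_3$ spans the canonical bundle of $J_\tau$, on which the projected Levi-Civita connection has connection form $-i\gamma$. Thus $\rho_\tau=-d\gamma$ is a globally defined closed form on $N$ representing $2\pi c_1(TM|_N,J_\tau)$. The structure equation reads
\begin{equation}\label{rho}
\rho_\tau=\mathcal R(\tau)|_N+a\wedge b,
\end{equation}
where $\mathcal R$ is the curvature operator, whose $\Lambda^+$ block is $W^++s/12$. In particular $|\rho_\tau|\le C(1+|\nabla\tau|^2)$. We write $\rho=\rho_u$.

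\begin{prop}\label{degree}
The functions $|\nabla\alpha|^2/f$ and $f|\rho|$ are integrable on $M\setminus Z$, and
$$\int_{M\setminus Z}\rho\wedge\alpha=-2\pi\kappa(\alpha).$$
\end{prop}

\begin{proof}
Take $\tau=u$, and let $J_1,J_2,J_3=J_1J_2$ correspond to $u,\tau_2,\tau_3$. We identify vectors and covectors, so that $*(\xi\wedge u)=J_1\xi$, and likewise for $\tau_2,\tau_3$. The equation $d(fu)=0$ becomes $J_1d\log f+J_2a+J_3b=0$. Taking norms gives
\begin{equation}\label{closed}
|d\log f|^2=|\nabla u|^2+2\langle J_1a,b\rangle\le2|\nabla u|^2.
\end{equation}
Since $|\nabla\alpha|^2=|df|^2+f^2|\nabla u|^2$, this contains the refined Kato inequality $|\nabla\alpha|^2\ge\frac32|df|^2$ of \cite{Se}.

Let $w=\langle W^+u,u\rangle$ and $\Delta=\operatorname{tr}\nabla d$. Pairing the Weitzenb\"ock formula $\nabla^*\nabla\alpha=2W^+\alpha-\frac s3\alpha$ with $u$ gives
\begin{equation}\label{weitz}
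\Delta f=f\big(|\nabla u|^2-2w+\tfrac s3\big).
\end{equation}
For $t>0$ the function $f_t=(f^2+t)^{1/2}$ is smooth on $M$. Off $Z$ it satisfies
$$\Delta f_t\ge\frac{f\Delta f}{f_t}\ge\frac{f^2}{f_t}|\nabla u|^2-Cf.$$
Integrating and letting $t\to0$, we see that $f|\nabla u|^2$ is integrable. By \eqref{rho}--\eqref{weitz}, so are $f|\rho|$, $|\nabla\alpha|^2/f$ and $\Delta f$.

Next, $*(a\wedge b\wedge u)=\langle J_1a,b\rangle$. Hence the same three formulas give
\begin{align*}
*(\rho\wedge\alpha)&=f\Big(2w+\frac s6+\frac12|d\log f|^2-\frac12|\nabla u|^2\Big)\\
&=\frac12\Big(sf+\frac{|\nabla\alpha|^2}f\Big)-\Delta f.
\end{align*}
It remains to check that $\Delta f$ has integral zero. The function $\beta_t=1-\beta(f/t)$ vanishes near $Z$ and tends to $1$ off $Z$ as $t\to0$, and
$$\Big|\int\beta_t\Delta f\Big|=\Big|\int\langle d\beta_t,df\rangle\Big|\le C\int_{0<f\le t}\frac{|df|^2}f\longrightarrow0.\qedhere$$
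\end{proof}

\section{Random sections}\label{secrandom}

In this section and the next, $(g,\alpha)$ and $A_k$ are as in Theorem \ref{adj}, and $k$ is large. Constants $C$, and those implicit in $O(\cdot)$, are independent of $k$ and of points of $M$.

The harmonic representative of $A_k$ is $\Omega=k\alpha+\eta_k$, where $\eta_k$ is bounded in every $C^j$ norm. Let $L$ be a Hermitian line bundle with $c_1(L)=A_k$, with a unitary connection of curvature $-2\pi i\Omega$. Define positive functions $r$ and $\ep$ on $M$ by
\begin{equation}\label{scale}
\max\{kfr^2,\ k|\nabla\alpha|r^3,\ kr^4\}=1,\qquad\ep=\max\{k|\nabla\alpha|r^3,\ kr^4\}.
\end{equation}
Length scales of this kind are used for magnetic Schr\"odinger operators \cite{Sh}. The number $\ep\le1$ measures how far $\Omega$ is from a constant K\"ahler form at the scale $r$. Directly from \eqref{scale},
\begin{equation}\label{basic}
C^{-1}k^{-1/2}\le r\le k^{-1/4},\qquad r^2\le C\ep,\qquad|1-kfr^2|\le\ep.
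\end{equation}
For the last inequality, note that $kfr^2=1$ wherever $\ep<1$.

Give $T_yM$ the complex structure $J_{u(y)}$. If $y\in Z$, use any positively oriented orthogonal one. For a section $\zeta$ of $L$, identify $L_y$ with $\C$ by a unit vector, and put
$$v=\zeta(y),\qquad\ell=r\nabla\zeta(y)=p+q,\qquad H=r^2\operatorname{Sym}\nabla^2\zeta(y),$$
where $p$ is complex linear and $q$ is antilinear. Let $Q$ be the complex bilinear part of $H$, and define $E$ by
\begin{equation}\label{hess}
H=Q-\pi v\,g+E.
\end{equation}
A \emph{Gaussian section} is a finite sum of smooth sections with independent standard complex Gaussian coefficients. We call a centred Gaussian vector \emph{uniform} if its covariance lies between $C^{-1}$ and $C$ times the identity. Our aim is the following.

\begin{prop}\label{jets}
There are $\ep_0>0$, independent of $k$, and a Gaussian section $\zeta$ of $L$ such that at every point of $M$:
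\begin{enumerate}
\item $\EE|H|^2\le C$ and $\EE|E|^2\le C\ep^2$;
\item $(v,p,q/\ep)\in\C^5$ is uniform;
\item if $\ep\le\ep_0$, then $(v,p,q/\ep,Q)\in\C^8$ is uniform.
\end{enumerate}
\end{prop}

\subsection{The length scale}
All the later error terms are controlled by the first part of the next lemma.

\begin{lemma}\label{slow}
{\rm(i)} For every $\delta>0$ we have $\int_M\ep^{2+\delta}r^{-4}=o(k)$.

{\rm(ii)} There is $c_0\in(0,1)$ with the following property. Put $R(x)=c_0\ep(x)^{-1/4}$. If $d(x,y)=t\,r(x)$ with $t\le R(x)$, then
$$\Big|\frac{r(y)}{r(x)}-1\Big|\le\min\Big\{\frac12,\ C\ep(x)(t+t^2)\Big\},\qquad\frac1{C(1+t)}\le\frac{\ep(y)}{\ep(x)}\le C(1+t).$$
\end{lemma}

\begin{proof}
Off $Z$ we have
$$k^{-1}\ep^2r^{-4}\le k|\nabla\alpha|^2r^2+kr^4\le\frac{|\nabla\alpha|^2}f+1,$$
which is integrable by Proposition \ref{degree}. Since $r\le(kf)^{-1/2}$, the function $\ep$ tends to zero pointwise off $Z$. Dominated convergence gives (i).

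For (ii), since $\nabla^2\alpha$ is bounded, Taylor's theorem gives
\begin{align*}
kr(x)^2\,\big|f(y)-f(x)\big|&\le C\ep(x)(t+t^2),\\
kr(x)^3\,\big||\nabla\alpha(y)|-|\nabla\alpha(x)|\big|&\le C\ep(x)t.
\end{align*}
So the first maximum in \eqref{scale}, evaluated at $y$ with $r(x)$ in place of $r(y)$, is $1+O(\ep(x)(t+t^2))$. As $\ep(x)(t+t^2)\le2c_0$, this proves the estimate for $r$ when $c_0$ is small. The estimate for $\ep$ then follows from $\big||\nabla\alpha(y)|-|\nabla\alpha(x)|\big|\le Ct\,r(x)$, since $\ep=kr^3\max\{|\nabla\alpha|,r\}$.
\end{proof}

\subsection{Peak sections}
The flat model is $\C^2$ with its standard form $\omega_0$, and the trivial bundle with connection form $\frac\pi2\sum(z_jd\bar z_j-\bar z_jdz_j)$ and curvature $-2\pi i\omega_0$. If $P$ is holomorphic, then $\zeta=Pe^{-\pi|z|^2/2}$ satisfies $\nabla_{\bar j}\zeta=0$, and hence $\nabla_{\bar j}\nabla_i\zeta=-\pi\delta_{ij}\zeta$. So in the model, with $r=1$, this section has $q=0$ and $E=0$ everywhere.

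For $x\in M$, identify $T_xM$ unitarily with $\C^2$ and use the chart $z\mapsto\exp_x(r(x)z)$ on $|z|\le R(x)$. It is a chart because $R(x)r(x)\le k^{-1/4}$. Trivialise $L$ by radial parallel transport. For the eight monomials
$$P=1,\ z_1,\ z_2,\ z_1^2,\ z_1z_2,\ z_2^2,\ \bar z_1,\ \bar z_2$$
define
$$\sigma_{x,P}=w_P\,P\,e^{-\pi|z|^2/2}\,\beta\big(|z|/R(x)\big),$$
where $w_P=1$ for the first six and $w_P=\ep(x)$ for the last two.

\begin{lemma}\label{peak}
Let $y$ have coordinate $z$, with $|z|\le R(x)$. In a suitable unitary frame of $T_yM$, the quantities $v,p,q,H,Q,E$ of $\sigma_{x,P}/w_P$ at $y$ differ from those of $Pe^{-\pi|z|^2/2}$ in the flat model by $O(\ep(x)e^{-2|z|})$.
\end{lemma}

\begin{proof}
Call a quantity \emph{small} if it is $O(\ep(x)(1+|z|)^N)$ for a fixed $N$. By Taylor's theorem, \eqref{scale} and \eqref{basic}, in the chart the forms $k\alpha-\omega_0$ and $\Omega-\omega_0$ are small, together with their first derivatives. The same holds for the difference between $r(x)^{-2}g$ and the Euclidean metric. In the radial gauge the connection form at $z$ is $-2\pi i\int_0^1t\,\Omega_{tz}(z,\cdot)\,dt$. So its difference from the model is small, together with its first derivatives.

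The estimate for $k\alpha-\omega_0$ shows that the complex structure at $y$ differs from the standard one by a small amount. This includes the case $y\in Z$, where the estimate says that $1$ is small. By Lemma \ref{slow}, $r(y)/r(x)-1$ is small. Finally, the cutoff has bounded derivatives and differs from $1$ only where $|z|\ge R(x)/2$, and there $1\le C\ep(x)|z|^4$. Every error is therefore a small quantity times $e^{-\pi|z|^2/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jets}]
By the Vitali covering lemma there is a finite set $\mathcal X\subset M$ such that the balls $B(x,c_0r(x)/10)$, $x\in\mathcal X$, are disjoint and the balls $B(x,c_0r(x)/2)$ cover $M$. Let
$$\zeta=\sum_{x\in\mathcal X}\sum_P\xi_{x,P}\,\sigma_{x,P}$$
with independent standard complex Gaussians $\xi_{x,P}$.

Fix $y$. By Lemmas \ref{slow} and \ref{peak}, each $\sigma_{x,P}$ whose support contains $y$ satisfies
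$$|v|+|p|+|H|\le Ce^{-|z|},\qquad|q|+|E|\le C\ep(y)e^{-|z|}$$
at $y$. For these $x$ the radius $r(x)$ is comparable to $r(y)$. By comparing volumes, at most $C(1+t)^4$ of them have $|z|\le t$. Summing the variances proves (1) and the upper bounds in (2) and (3).

For the lower bounds, choose $x\in\mathcal X$ with $|z|<c_0/2$, so that $\ep(x)$ and $\ep(y)$ are comparable. By independence it is enough to consider the eight terms belonging to $x$. The linear map from their coefficients to $\big((v,p,Q),\,q/\ep(x)\big)$ has the block form
$$\begin{pmatrix}T_1+O(\ep)&O(\ep)\\O(1)&T_2+O(\ep)\end{pmatrix},$$
where $T_1,T_2$ come from the flat model. The matrix $T_2$ is $e^{-\pi|z|^2/2}$ times the identity. In terms of the Taylor coefficients of $P$ at $z$, the matrix $T_1$ is triangular with diagonal entries bounded away from zero. So the whole matrix has a bounded inverse when $\ep\le\ep_0$, for a suitable $\ep_0$. This proves (3), and also (2) at such points.

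If $\ep(y)>\ep_0$, the weights $w_P$ are bounded below. The $1$-jets at $y$ of the five sections with $P=1,z_j,\bar z_j$ then form a basis with bounded inverse, which gives (2).
\end{proof}

\section{The topology of the zero set}\label{sectop}

In this section we prove Theorem \ref{adj}. Let $\zeta$ be the section of Proposition \ref{jets}. By Sard's theorem it is almost surely transverse to zero, and then $\Sigma=\zeta^{-1}(0)$ is a surface in the class $A_k$.

\begin{prop}\label{euler}
$\EE\,\big|\chi(\Sigma)+A_k^2+k\kappa(\alpha)\big|=o(k)$.
\end{prop}

\begin{prop}\label{components}
$\EE\,b_0(\Sigma)=o(k)$.
\end{prop}

Both proofs use the Kac--Rice formula (see \cite[Chapter 6]{AW}). Let $X$ be a smooth section of a Euclidean vector bundle over a Riemannian manifold $N$, depending linearly on a finite-dimensional Gaussian vector. Suppose each $X(y)$ is non-degenerate, with density $\phi_y$. Then $X$ is almost surely transverse to zero, and for every measurable $\Psi\ge0$ depending on the point and the sample,
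\begin{equation}\label{KR}
\EE\int_{X^{-1}(0)}\Psi=\int_N\phi_y(0)\,\EE\big[\Psi\operatorname{Jac}(\nabla X)\,\big|\,X(y)=0\big]\,dy.
\end{equation}
This is the coarea formula for the two projections of the set of pairs $(y,X)$ with $X(y)=0$.

We also use three elementary facts about centred Gaussian vectors. All their $L^j$ norms are controlled by the $L^2$ norm. Conditioning on the vanishing of linear functionals does not increase the covariance. If some coordinates of a uniform vector are conditioned to vanish, the others remain uniform.

\subsection{The Euler characteristic}
We first cut off the region where $\ep$ is large. On $M\setminus Z$ put
$$F=\frac{|\nabla\alpha|^2}{kf^3}+\frac1{k^2f^4},\qquad\psi=\beta(F).$$
The function $\psi$ extends smoothly by zero to $M$, and it tends to $1$ pointwise off $Z$ as $k\to\infty$. If $F<1$ or $\ep<1$, then $kfr^2=1$ and $\ep^2\le F\le2\ep^2$. Hence $\psi=1$ where $\ep\le\frac12$. On the support of $\psi$ we have $kf^2\ge1$ and $|\nabla\alpha|/f\le1/r$. Since $|dF|\le C|\nabla\alpha|\big(k^{-1}f^{-3}+F/f\big)$, it follows that
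\begin{equation}\label{cut}
|d\psi|+|\nabla u|\le Cr^{-1},\qquad|\rho|\le Cr^{-2}\qquad\text{on }\operatorname{supp}\psi.
\end{equation}

\begin{proof}[Proof of Proposition \ref{euler}]
Let $\tau$ be the unit section of $\Lambda^+|_\Sigma$ for which $T\Sigma$ is a positively oriented $J_\tau$-complex line. Then
$$\int_\Sigma\rho_\tau=2\pi\big(\chi(\Sigma)+A_k^2\big).$$
We compare this first with $\int_\Sigma\psi\rho$, and then with an integral over $M$.

\emph{Step 1.} Where $u$ is defined and $\tau\ne-u$, the shortest rotation of $\Lambda^+$ taking $u$ to $\tau$ identifies the oriented planes $u^\perp$ and $\tau^\perp$. The difference of their connections is a real $1$-form $\vartheta$ on this part of $\Sigma$, with $d\vartheta=\rho-\rho_\tau$. The rotation is a smooth equivariant function of $(u,\tau)$. Hence $|\vartheta|\le C(|\nabla u|+|\nabla\tau|)$ where $\langle\tau,u\rangle\ge-\frac12$.

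Put $h=\psi\,\beta(\frac12-\langle\tau,u\rangle)$. Then $h\vartheta$ is smooth on $\Sigma$, and $\rho_\tau$ has the same integral as
$$\rho_\tau+d(h\vartheta)=(1-h)\rho_\tau+h\rho+dh\wedge\vartheta.$$
This form equals $\psi\rho$ outside the closed set
$$\mathcal B=\{y\in\Sigma:\ \ep(y)\ge\tfrac12\ \text{ or }\ \langle\tau,\alpha\rangle\le0\}.$$
By \eqref{rho} and \eqref{cut}, we obtain
\begin{equation}\label{step1}
\Big|2\pi\big(\chi(\Sigma)+A_k^2\big)-\int_\Sigma\psi\rho\Big|\le C\int_{\mathcal B}\big(r^{-2}+|\nabla\tau|^2\big).
\end{equation}

\emph{Step 2.} We show that the right side of \eqref{step1} has expectation $o(k)$. Put $\nu=\re\ell\wedge\im\ell$ and $D=|\ell|^2/|\nu|\ge C^{-1}$. On $\Sigma$ we have $\tau=\nu^+/|\nu^+|$, and $|\nu^+|=|\nu|/\sqrt2$ because $\nu$ is decomposable. Also $\nabla^2\zeta$ is symmetric on $\Sigma$. Hence
$$r|\nabla\tau|\le C|\ell||H|/|\nu|,\qquad\operatorname{Jac}(\nabla\zeta)\le Cr^{-2}|\nu|.$$
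By \eqref{KR}, Proposition \ref{jets} and H\"older's inequality,
\begin{align*}
\EE\int_{\mathcal B}\big(r^{-2}+|\nabla\tau|^2\big)&\le C\int_Mr^{-4}\,\EE\big[D\,(|\ell|^2+|H|^2)\,1_{\mathcal B}\,\big|\,v=0\big]\\
&\le C\int_Mr^{-4}\,\EE\big[D^{4/3}1_{\mathcal B}\,\big|\,v=0\big]^{3/4}.
\end{align*}

Given $v=0$, the density of $\ell\in\R^8$ is at most $C\ep^{-4}\exp\big(-(|p|^2+\ep^{-2}|q|^2)/C\big)$. Now $\langle\nu,u\rangle$ is a positive multiple of $|p|^2-|q|^2$, so on $\mathcal B$ either $\ep\ge\frac12$ or $|p|\le|q|$. In both cases the density is at most $C\ep^{-4}\exp(-|\ell|^2/C\ep^2)$.

The function $D^{4/3}$ is homogeneous of degree zero and locally integrable on $\R^8$. Indeed, $|\nu|$ is a constant times the product of $|\re\ell|$ and the length of the component of $\im\ell$ in the three-dimensional space $(\re\ell)^\perp$. By scaling,
$$\EE\big[D^{4/3}1_{\mathcal B}\,\big|\,v=0\big]\le C\ep^{-4}\int_{\R^8}D^{4/3}e^{-|\ell|^2/C\ep^2}\,d\ell\le C\ep^4.$$
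So the expectation is at most $C\int_M\ep^3r^{-4}$, which is $o(k)$ by Lemma \ref{slow}.

\emph{Step 3.} As currents, $d\im(\nabla\zeta/\zeta)=2\pi([\Sigma]-\Omega)$. Since $\rho$ is closed,
$$\int_\Sigma\psi\rho=\int_M\psi\rho\wedge\Omega+\frac1{2\pi}\int_M\im\frac{\nabla\zeta}\zeta\wedge d\psi\wedge\rho.$$
We have $\EE|v|^{-3/2}\le C$, so $\EE|\nabla\zeta/\zeta|\le C/r$ by H\"older's inequality. By \eqref{cut} and Lemma \ref{slow}, the expected absolute value of the last term is at most $C\int_{\ep\ge1/2}r^{-4}=o(k)$.

Finally, Proposition \ref{degree} and dominated convergence give
$$\int_M\psi\rho\wedge k\alpha=-2\pi k\kappa(\alpha)+o(k).$$
Since $f\ge k^{-1/2}$ on the support of $\psi$, we also have $|\int\psi\rho\wedge\eta_k|\le Ck^{1/2}\int f|\rho|=o(k)$. Together with Steps 1 and 2, this proves the proposition.
\end{proof}

\subsection{The number of components}
We use Morse theory for $|\zeta|$, as in the proof of the Lefschetz theorem in \cite{D}. Critical points of index one can occur here, and we show that they are rare. Bounding expected Betti numbers by counting critical points is a standard device; see for example \cite{GW}.

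\begin{proof}[Proof of Proposition \ref{components}]
Let $\mathcal S$ be the unit circle bundle of $L$, with the metric defined by $g$ and the connection, and let $\varphi(e)=\re\langle\zeta,e\rangle$ for $e\in\mathcal S$. Critical points of $|\zeta|$ on $M\setminus\Sigma$ correspond to critical points of $\varphi$ with $\varphi>0$. Use $e$ to identify $L_y$ with $\C$. Take as coordinates the angle in the fibre and normal coordinates at $y$ scaled by $r(y)$. In the radial gauge, the differential of $\varphi$ is $X=(\im v,\re\ell)$. At a critical point with $v>0$, the Hessians of $\varphi$ and of $|\zeta|$ are
$$\mathcal H=\begin{pmatrix}-v&\im\ell\\(\im\ell)^T&\re H\end{pmatrix},\qquad S=\re H+\frac{\im\ell\otimes\im\ell}v.$$

The vector $X$ is uniform by Proposition \ref{jets}. Hence $\varphi$ is almost surely a Morse function. Since $\det\mathcal H=-v\det S$, so is $|\zeta|$ on $M\setminus\Sigma$. Let $n_1$ be the number of its critical points of index one. The connected manifold $M$ is built from a tubular neighbourhood of $\Sigma$ by attaching one handle for each critical point, so $b_0(\Sigma)\le1+n_1$.

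Let $\EE_0$ and $\PP_0$ denote expectation and probability given $X=0$, and let $\mathcal I$ be the event that $v>0$ and $S$ is non-degenerate of index one. The scaling contributes a factor $r^4$ to the density in \eqref{KR} and $r^{-8}$ to the Jacobian. Thus
$$\EE\,n_1\le C\int_{\mathcal S}r^{-4}\,\EE_0\big[|\det\mathcal H|\,1_{\mathcal I}\big].$$
By Lemma \ref{slow}, it is enough to prove
\begin{equation}\label{goal}
\EE_0\big[|\det\mathcal H|\,1_{\mathcal I}\big]\le C\ep^{9/4}.
\end{equation}
The left side is bounded, so we may assume that $\ep\le\ep_0$.

Since $\re\ell=\re(p+\bar q)$, the vector $(X,\re v,q/\ep,Q)$ is obtained from $(v,p,q/\ep,Q)$ by a bounded real linear map with bounded inverse. So, given $X=0$, the vector $(v,Q)\in\R\times\C^3$ is uniform, and $|p|=|q|$. Put $m=|q|+|E|$. Each moment of $m/\ep$ and of $H$ is bounded.

Let $\lambda\le\lambda'$ be the singular values of the complex symmetric form $Q$. The eigenvalues of $\re Q$ are $-\lambda',-\lambda,\lambda,\lambda'$. By \eqref{hess},
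$$S=\re Q-\pi v\,g+O(m+m^2/v).$$
On $\mathcal I$ the second smallest eigenvalue of $S$ is positive, and therefore $\lambda+\pi v\le C(m+m^2/v)$. It follows that on $\mathcal I$
\begin{equation}\label{onI}
v\le Cm,\qquad\lambda v\le Cm^2,\qquad|\det\mathcal H|\le Cm\,(m+|H|)^4.
\end{equation}
The last bound holds because the first row of $\mathcal H$ is $O(m)$.

The function $1/\lambda=\lambda'/|\det Q|$ is homogeneous and locally integrable on $\C^3$. Integrating first in $v$, we get $\PP_0(\lambda|v|\le t)\le Ct$ for all $t>0$. Using also the tenth moment of $m/\ep$, we find
$$\PP_0(\mathcal I)\le\PP_0\big(m>\ep^{5/6}\big)+\PP_0\big(\lambda|v|\le C\ep^{5/3}\big)\le C\ep^{5/3}.$$
The bound for $|\det\mathcal H|$ in \eqref{onI} has $L^4$ norm at most $C\ep$. By H\"older's inequality, the left side of \eqref{goal} is at most $C\ep\cdot(\ep^{5/3})^{3/4}=C\ep^{9/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adj}]
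By Propositions \ref{euler} and \ref{components}, for each large $k$ we can choose a transverse sample in such a way that
$$\big|\chi(\Sigma)+A_k^2+k\kappa(\alpha)\big|+b_0(\Sigma)=o(k).$$
The surface $\Sigma$ is non-empty because $A_k^2>0$. Join its components by $b_0(\Sigma)-1$ thin tubes, respecting orientations. This preserves the homology class and changes the Euler characteristic by $o(k)$.
\end{proof}

\section{Harmonic pairs from surfaces}\label{secmetric}

In this section we prove the following converse, and then deduce Theorem \ref{main} and Corollary \ref{equiv}.

\begin{prop}\label{converse}
Let $\Sigma$ be a connected surface with $\Sigma^2>0$. There is a sequence of harmonic pairs with $[\alpha]=[\Sigma]$ along which
$$\frac1{4\pi}\int_Ms\,|\alpha|\longrightarrow\chi(\Sigma)+\Sigma^2.$$
\end{prop}

We will adjust metrics by polar decomposition. Where $\alpha\wedge\alpha>0$, write $\alpha=g(B\cdot,\cdot)$ and put
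\begin{equation}\label{polar}
g'=(\det B)^{-1/4}\,g\big(\sqrt{-B^2}\,\cdot,\cdot\big).
\end{equation}
Then $\alpha$ is $g'$-self-dual, and $g'=g$ at points where $\alpha$ was already self-dual. So if $\alpha$ is $g$-self-dual outside a compact set on which $\alpha\wedge\alpha>0$, then $g'$ extends by $g$ to a smooth metric on $M$.

The next lemma is close to a theorem of Gay and Kirby \cite{GK}. Their construction adds handles to the surface, which we cannot afford, so we give a different proof.

\begin{lemma}\label{positive}
There is a harmonic pair with $[\alpha]=[\Sigma]$ and $\alpha|_\Sigma>0$.
\end{lemma}

\begin{proof}
Let $B_i$ be integral classes forming a basis of $H_2(M;\R)$. For a large integer $l$, the classes $[\Sigma]$ and $l[\Sigma]\pm B_i$ have positive squares and positive pairwise products. Represent them in turn by connected surfaces $\Sigma_0=\Sigma,\Sigma_1,\Sigma_2,\dots$ in general position. A negative intersection of $\Sigma_j$ with an earlier $\Sigma_i$ can be cancelled against a positive one, by tubing $\Sigma_j$ along an arc in $\Sigma_i$ which avoids all other intersection points. So we may assume that all intersections are positive. The classes $[\Sigma_j]$ span $H_2(M;\R)$, and their sum is a positive multiple of $[\Sigma]$.

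Make each $\Sigma_j$ a Riemann surface, and make its normal bundle a holomorphic line bundle with a Hermitian norm $\|\cdot\|$ of positive curvature. Plumb these bundles by the maps $(z,w)\mapsto(w,z)$ in holomorphic trivialisations. As the intersections are positive, this gives a complex structure $I$ on a neighbourhood of $\Gamma=\bigcup\Sigma_j$. Let $\Phi(t)$ be a smooth convex function which vanishes for $t\le t_0$, with $t_0$ large, and equals $t+e^{-t}+\mathrm{const}$ near $+\infty$. Near $\Sigma_j$ put
$$\omega_j=\frac i{2\pi}\partial\bar\partial\,\Phi\big(-\log\|\cdot\|^2\big).$$
Off $\Sigma_j$, the form $i\partial\bar\partial(-\log\|\cdot\|^2)$ is the pullback of the curvature form. So $\omega_j$ is semi-positive, extends smoothly across $\Sigma_j$, and is positive definite along $\Sigma_j$. It is closed, is supported in a tubular neighbourhood of $\Sigma_j$, and has integral $\Sigma_j^2$ over $\Sigma_j$. Hence it represents $[\Sigma_j]$. The sum $\omega=\sum\omega_j$ is semi-positive, and is a K\"ahler form on a neighbourhood $U$ of $\Gamma$.

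Fix a metric $g_*$ on $M$ which is $I$-Hermitian near the support of $\omega$, and for $\delta>0$ let $g_\delta=\delta g_*+\omega(\cdot,I\cdot)$. Let $\lambda_1\ge\lambda_2\ge0$ be the eigenvalues of $\omega$ with respect to $g_*$. The $g_\delta$-anti-self-dual part of $\omega$ satisfies
$$|\omega^-|^2\,d\mathrm{vol}_{g_\delta}=\frac{\delta^2(\lambda_1-\lambda_2)^2}{4(\lambda_1+\delta)(\lambda_2+\delta)}\,d\mathrm{vol}_{g_*}\le\frac{\delta\lambda_1}4\,d\mathrm{vol}_{g_*}.$$
Take the Hodge decomposition $\omega=\alpha_\delta+\alpha_\delta'+d\xi$ for $g_\delta$, where $\alpha_\delta$ and $\alpha_\delta'$ are the self-dual and anti-self-dual harmonic parts. Stokes' theorem gives $\|d\xi\|^2=2\|d^-\xi\|^2$ in $L^2(g_\delta)$, so
$$\|\omega-\alpha_\delta\|^2=\|\alpha'_\delta\|^2+2\|d^-\xi\|^2\le2\|\omega^-\|^2=O(\delta).$$
On $U$ the metrics $g_\delta$ converge smoothly to a metric as $\delta\to0$. By interior elliptic estimates, $\alpha_\delta\to\omega$ smoothly on compact subsets of $U$.

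In particular the periods of $\alpha_\delta-\omega$ over the $\Sigma_j$ tend to zero, so $[\alpha_\delta]\to[\omega]$. Fix closed forms $\omega_j'$ representing $[\Sigma_j]$ with compact support in $U$. There are numbers $t_j(\delta)\to0$ such that $\alpha=\alpha_\delta+\sum t_j\omega_j'$ is cohomologous to $\omega$. For small $\delta$ this form is positive on $\Sigma$ and has positive square on the supports of the $\omega_j'$. Elsewhere it is $g_\delta$-self-dual. Apply \eqref{polar} and rescale $\alpha$.
\end{proof}

We now inflate along $\Sigma$, in the sense of Lalonde and McDuff \cite{LM}, keeping the metric K\"ahler in the inflated region.

\begin{proof}[Proof of Proposition \ref{converse}]
Let $n=\Sigma^2$. Scale the form of Lemma \ref{positive} to a form $\alpha_1$ in the class $2\pi[\Sigma]$. Let $g_\Sigma$ be a metric on $\Sigma$ with area form $\sigma=\alpha_1|_\Sigma$, so that its area is $2\pi n$. Let $Y\to\Sigma$ be a circle bundle with a connection form $\theta$ of period $2\pi$ such that $d\theta=\sigma$. For $T\ge1$, let $N_T$ be the disk bundle obtained from $Y\times(\mu_0,T]$ by collapsing the circles at the level $T$. If $\mu$ is the second coordinate, then $d(\mu\theta)$ is a symplectic form on $N_T$. The zero section has square $n$ and area $2\pi nT$. By the symplectic neighbourhood theorem, a neighbourhood of $\Sigma$ in $(M,\alpha_1)$ is isomorphic to $N_1$ for some $\mu_0\in(0,1)$.

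Fix $\mu_1\in(\mu_0,1)$ and replace $N_1$ by $N_T$. A radial diffeomorphism, equal to the identity for $\mu\le\mu_1$, identifies the result with $M$. We obtain a closed form $\alpha_T$ which agrees with $\alpha_1$ outside a tubular neighbourhood of $\Sigma$. Evaluating on $\Sigma$ shows that $[\alpha_T]=2\pi T[\Sigma]$.

Choose a smooth function $\phi>0$ on $(\mu_0,T)$ which equals $1$ on $(\mu_0,\mu_1]$ and $2(T-\mu)$ near $T$. Calabi's ansatz (see \cite{HS}) gives a smooth K\"ahler metric
$$\mu\,g_\Sigma+\phi^{-1}d\mu^2+\phi\,\theta^2$$
on $N_T$. Its K\"ahler form is $d(\mu\theta)$, its volume form is $\mu\,\sigma\wedge d\mu\wedge\theta$, and its scalar curvature is $\big(s_\Sigma-(\mu\phi)''\big)/\mu$. In the collar $\mu_0<\mu<\mu_1$, interpolate between this metric and the original one and apply \eqref{polar}. This gives harmonic pairs $(g_T,\alpha_T)$ which do not depend on $T$ outside $\{\mu\ge\mu_1\}$. By Gauss--Bonnet and the equality $(\mu\phi)'(T)=-2T$,
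\begin{align*}
\int_Ms\,|\alpha_T|&=O(1)+2\pi\int_{\mu_1}^T\big(4\pi\chi(\Sigma)-2\pi n(\mu\phi)''\big)\,d\mu\\
&=8\pi^2\big(\chi(\Sigma)+n\big)T+O(1).
\end{align*}
The pairs $(g_T,\alpha_T/2\pi T)$ with $T\to\infty$ have the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x_k=(k^2A^2+2-2G(kA))/k$, and let $\mathsf S$ be the supremum in the theorem. Apply Proposition \ref{converse} to a connected surface of least genus in the class $kA$, and divide the forms by $k$. This shows that harmonic pairs in the class $A$ exist, and that $x_k\le\mathsf S$ for every $k$. On the other hand, for each such pair Theorem \ref{adj} gives
$$\liminf_{k\to\infty}x_k\ge-\kappa(\alpha)=\frac1{4\pi}\int_Ms\,|\alpha|+\frac1{4\pi}\int_{M\setminus Z}\frac{|\nabla\alpha|^2}{|\alpha|}.$$
Hence $x_k\to\mathsf S$. If the pair attains $\mathsf S$, then $\nabla\alpha$ vanishes on the dense set $M\setminus Z$. So $\alpha$ is a non-zero parallel self-dual form, and $g$ is K\"ahler.
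\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
Assume (a). Given a harmonic pair, choose integral classes $A_k$ at bounded distance from $k[\alpha]$. They have positive square for large $k$, so Theorem \ref{adj} gives $|c\cdot A_k|\le k\kappa(\alpha)+o(k)$. This proves (b). Clearly (b) implies (c), and (c) implies (a) by Proposition \ref{converse}.
\end{proof}

\section{Closed $J$-anti-invariant forms}\label{secJ}

In this section $\alpha$ is a non-trivial closed $J$-anti-invariant form. If $g$ is compatible with $J$ and has fundamental form $\omega$, then $\Lambda^+=\R\omega\oplus\Lambda_J^-$ orthogonally. So $(g,\alpha)$ is a harmonic pair.

We use two known results. The groups $H_J^+(M)$ and $H_J^-(M)$ are orthogonal complements for the intersection form \cite{DLZ}. The zero set $Z$ of $\alpha$ is the support of a $J$-holomorphic $1$-subvariety, the zero divisor \cite[Theorem 1.1]{BZ}. In particular $Z$ is obtained from finitely many closed Riemann surfaces by identifying finitely many points.

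\begin{proof}[Proof of Theorem \ref{anti}]
Since $\omega$ is a unit section of $\Lambda^+$ orthogonal to $u$, in Section \ref{secdeg} we may take $\tau_2=\omega$ on all of $M\setminus Z$. Then $\rho=-d\gamma$ globally on $M\setminus Z$, and $|\gamma|\le|\nabla\omega|$ is bounded. With $\beta_t=1-\beta(f/t)$, Stokes' theorem gives
$$\Big|\int_M\beta_t\,\rho\wedge\alpha\Big|=\Big|\int_Md\beta_t\wedge\gamma\wedge\alpha\Big|\le C\int_{0<f\le t}|df|\longrightarrow0.$$
So $\kappa(\alpha)=0$ by Proposition \ref{degree}. If $c$ is an adjunction class, Corollary \ref{equiv} gives $c\cdot[\alpha]=0$. This holds for every closed anti-invariant form of every almost complex structure. In particular $c\in H_J^+(M)$.

Now let $\eta$ be a closed $2$-form with compact support in $M\setminus Z$. Write $\eta=\alpha(B\cdot,\cdot)$, with $B=0$ near $Z$. Then $\alpha(B\cdot,\cdot)=\alpha(\cdot,B\cdot)$. For small $t$, the automorphism $V=(1+tB)^{1/2}$ therefore satisfies $\alpha(V\cdot,V\cdot)=\alpha+t\eta$. So the closed form $\alpha+t\eta$ is anti-invariant for $V^{-1}JV$, and the first paragraph gives $c\cdot[\eta]=0$.

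By Poincar\'e duality on $M\setminus Z$, the class $c$ restricts to zero there. It therefore comes from $H^2(M,M\setminus Z;\R)\cong H_2(Z;\R)$, which is spanned by the irreducible components of $Z$.
\end{proof}

A complex K3 surface has $h_J^-=2$. The next result shows that the existence of closed anti-invariant forms is not determined by the homeomorphism type.

\begin{cor}
There is a smooth oriented $4$-manifold, homeomorphic to the K3 surface by an orientation-preserving map, on which $h_J^-=0$ for every almost complex structure $J$.
\end{cor}

\begin{proof}
The K3 surface contains three disjoint nuclei \cite{GM}. Their fibres $T_1,T_2,T_3$ are linearly independent in homology, and $T_i\cdot T_j=0$. Perform knot surgery with the trefoil along each of them. By \cite{FS98}, the resulting manifold is homeomorphic to K3, and its Seiberg--Witten invariant is $\prod_j(t_j-1+t_j^{-1})$ with $t_j=\exp(2[T_j])$. So each $2[T_j]$ is a basic class.

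By Theorem \ref{anti}, a non-trivial closed anti-invariant form would have its class orthogonal to all three $[T_j]$. This class has positive square. But in signature $(3,19)$, the orthogonal complement of a three-dimensional isotropic subspace is negative semi-definite.
\end{proof}

\section{Further discussions}

\subsection{Positive scalar curvature}
The Yamabe constant $Y(g)$ of the conformal class of $g$ is the infimum of $\int_M(6|d\varphi|^2+s\varphi^2)$ over functions with $\int_M\varphi^4=1$. It gives an upper bound for the genus.

\begin{cor}\label{yamabe}
In the situation of Theorem \ref{adj},
$$2G(A_k)-2\le A_k^2-\frac{Y(g)}{4\sqrt2\,\pi}\sqrt{A_k^2}+o(k).$$
In particular, if $b^+(M)>0$ and $M$ has a metric of positive scalar curvature, then $M$ contains a connected surface with $\Sigma^2>0$ and $2\,\mathrm{genus}(\Sigma)-2<\Sigma^2$.
\end{cor}

\begin{proof}
Use $(f^2+t)^{1/4}$ as a test function and let $t\to0$. With the refined Kato inequality this gives
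$$-4\pi\kappa(\alpha)\ge\int_{M\setminus Z}\Big(sf+\frac32\frac{|df|^2}f\Big)\ge Y(g)\Big(\int_Mf^2\Big)^{1/2}=Y(g)\sqrt{[\alpha]^2/2}.$$
Since $\sqrt{A_k^2}=k\sqrt{[\alpha]^2}+O(1)$, the result follows from Theorem \ref{adj}.
\end{proof}

The constant is sharp, since the Fubini--Study metric has $Y=12\sqrt2\,\pi$. Corollary \ref{yamabe} also gives a geometric reason for the vanishing theorem of \cite{W}: positive scalar curvature produces a surface which violates the adjunction inequality. This reasoning applies to any invariant which obeys that inequality. Examples are the Donaldson polynomials of simply connected manifolds with odd $b^+\ge3$ \cite{KM93}, and the Ozsv\'ath--Szab\'o invariants when $b^+>1$ \cite{OS}. No comparison with Seiberg--Witten theory is needed.

\subsection{Taubes' program}
The proof of Theorem \ref{main} shows that the limit in that theorem also equals $-\inf\kappa(\alpha)$, taken over harmonic pairs in the class $A$. If $b^+>1$ and $A$ contains a symplectic form with canonical class $K$, then $K$ is a basic class by Taubes' theorem \cite{T94}. By Corollary \ref{equiv} the infimum is then $K\cdot A$, and the symplectic form attains it. In general we know only that it is at least $|c\cdot A|$ for every basic class $c$.

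\begin{question}
Suppose $M$ is simply connected, with $b^+>1$ and a non-zero Seiberg--Witten invariant, and let $A^2>0$. Is the infimum of $\kappa(\alpha)$ over harmonic pairs in the class $A$ equal to the maximum of $|c\cdot A|$ over the basic classes?
\end{question}

By Theorem \ref{main}, this variational question is equivalent to asking whether the adjunction inequality is sharp up to $o(k)$ for the classes $kA$.

\end{document}
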